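# MIRO: Learning a mixture of two Gaussians at the optimal rate via Rayleigh quotient optimization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the estimation of a mixture of two Gaussian distributions on $\mathbb R^d$ with unknown weights, means and covariance matrices. The minimax total variation error from $N$ observations is $d/\sqrt N$ up to logarithmic factors. The estimators known to attain it need exponential time, and the known polynomial-time methods use far more data. We propose a polynomial-time method, MIRO (Mixture Identification via Rayleigh Optimization), that attains this rate. It needs no condition on the weights, the separation or the condition numbers, and it returns a mixture of two Gaussians. Fourth moments are tested only against products of two quadratic functions, for which about $d^2$ observations suffice. When the components are far apart, a Rayleigh quotient isolates one of them. When they are close, an identity for the third and fourth cumulants makes the moment equations stably invertible.

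*Key words:* Gaussian mixture, Rayleigh quotient, method of moments, minimax rate, computational efficiency.

## 1. Introduction

Data from two populations often arrive without labels. The basic model for such data, fitted to univariate measurements by Pearson (1894), is

$$P=\pi_1G_1+\pi_2G_2,\qquad G_j=N(\mu_j,\Sigma_j),\qquad \pi_2=\pi\le 1/2,\quad \pi_1=1-\pi .$$

We want to estimate $P$ in total variation (TV) from $N$ independent observations in $\mathbb R^d$. Two aspects of this problem are understood separately.

- *Statistical accuracy.* Already for one Gaussian the minimax error is of order $\min\{1,d/\sqrt N\}$ [Devroye, Mehrabian and Reddad (2020)]. Ashtiani et al. (2020) attain this order for mixtures, up to logarithms, by an exponential-time search.
- *Computation.* Kalai, Moitra and Valiant (2010) gave a polynomial-time method, which Hardt and Price (2015) improved. Their sample sizes for TV error are polynomials of large degree in the dimension and the inverse accuracy.

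To our knowledge, the following question has remained open.

> Can a polynomial-time method learn two arbitrary Gaussians from essentially as few observations as are needed to learn one?

We answer it affirmatively. Our starting point is the treatment of the labeled problem by Fan, Ke, Liu and Xia (2015). They choose a quadratic projection by maximizing a Rayleigh quotient. They avoid estimating the $O(d^4)$ fourth cross-moments because the variance of a quadratic function within a class has a closed form. Section 6 compares our work with the literature in more detail.

### 1.1. Rayleigh quotient with and without labels

For a quadratic function $q$, the variance under $P$ splits into a within-class and a between-class part:

$$\operatorname{var}_P(q)=\pi_1\operatorname{var}_{G_1}(q)+\pi_2\operatorname{var}_{G_2}(q)+\pi_1\pi_2\{G_2(q)-G_1(q)\}^2. \tag{1.1}$$

With labels, one maximizes the ratio of the two parts. Without labels, we maximize $\operatorname{var}_P(q)/\operatorname{var}_\Gamma(q)$, where $\Gamma$ is the single Gaussian with the observed mean and covariance. This is an eigenvalue problem of size $O(d^2)$, and its matrix can be estimated in operator norm from about $d^2$ observations. Three situations arise.

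(a) If the between-class part is large, the maximizer defines a region containing points of only one component.

(b) If it is moderate or small, we recover the mixture from the same matrix and its third-order analogue.

(c) If one component is nearly degenerate, moments do not determine it in TV. We then subtract the other component and rescale repeatedly.

### 1.2. Objective of the paper

We work in the following setting.

- The matrices $\Sigma_1,\Sigma_2$ are positive definite and otherwise arbitrary.
- The weight $\pi$ may be arbitrarily small.
- The components may be arbitrarily close or arbitrarily far apart.

We prove that MIRO has TV error at most $Cd(\log N)^C/\sqrt N$ and runs in polynomial time.

Section 2 develops the population identities and Section 3 describes the method. Section 4 collects the estimation tools. Section 5 states the results, Section 6 discusses them, and Section 7 contains the proofs.

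**Notation.** Write $\nu(f)=\int f\,d\nu$ and $\gamma=N(0,I)$. A *quadratic* is a polynomial of degree at most two, and a *form* is a homogeneous polynomial. The letters $C,c$ denote positive absolute constants that may change.

The sample is split into batches of size $n=\lfloor N/(10\log N)\rfloor$, and $\widehat P$ is the empirical measure of the batch in use. Put

$$L=\log n,\qquad \varepsilon=d/\sqrt n .$$

A large absolute constant $C_0$ is chosen last. We write $\tilde O(x)$ for a quantity bounded by $L^Cx$, with $C$ independent of $C_0$. We assume that $n$ is large and $L^{C_0}\varepsilon\le c$, since the main theorem is otherwise trivial. The mixture is *regular* if $\pi\ge L^{C_0}\varepsilon$. In that case each of the finitely many terms $\tilde O(\varepsilon)/\pi$ below is smaller than any fixed negative power of $L$ that we need.

## 2. Rayleigh quotient for quadratic functions

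### 2.1. Two Gaussians

Given a Gaussian $\Gamma$, call a quadratic $q$ *$\Gamma$-normalized* if $\Gamma(q)=0$ and $\Gamma(q^2)=1$. For another Gaussian $G$, let

$$\rho(G\mid\Gamma)=\max\{G(q): q\text{ is }\Gamma\text{-normalized}\}.$$

Thus $\rho^2$ is the largest value of the Rayleigh quotient $\{G(q)-\Gamma(q)\}^2/\operatorname{var}_\Gamma(q)$.

Choose coordinates in which $\Gamma=\gamma$. A normalized quadratic is $q=x^\top Bx-\operatorname{tr}B+b^\top x$ with $2\|B\|_F^2+|b|^2=1$. For $G=N(\mu,\Sigma)$ and $M=\Sigma+\mu\mu^\top$,

$$\rho^2=|\mu|^2+\tfrac12\|M-I\|_F^2,\qquad \operatorname{var}_G(q)=2\operatorname{tr}(B\Sigma B\Sigma)+(2B\mu+b)^\top\Sigma(2B\mu+b). \tag{2.1}$$

The second formula is the Gaussian case of Proposition 2.1 of Fan et al. (2015).

**Proposition 2.1.** *In this notation the following hold.*

(i) *$\operatorname{var}_G(q)\le C(1+\|M\|_{op})^2$. If $\rho\le1$, then $|\operatorname{var}_G(q)-1|\le C\rho$.*

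(ii) *$G(p^2)\le C(1+\rho)^2\,\Gamma(p^2)$ for every quadratic $p$.*

(iii) *If $\rho\le c$, then $\chi^2(G\mid\Gamma)\le C\rho^2$, and so $\operatorname{TV}(G,\Gamma)\le C\rho$.*

(iv) *Let the means and covariances of two Gaussians $G,G'$ differ by at most $\delta$ in Euclidean and Frobenius norm. If one covariance is $\succeq\sigma^2I$, with $\sigma\le1$ and $\delta\le c\sigma^2$, then $\rho(G\mid G')\le C\delta/\sigma^2$.*

Parts (i), (ii) and (iv) follow directly from (2.1). Part (iii) follows from the closed form of the $\chi^2$ divergence between Gaussians.

### 2.2. Cumulants of the mixture

On polynomials in $t\in\mathbb R^d$ we use the inner product $\langle t^\alpha,t^{\alpha'}\rangle=\alpha!\,1\{\alpha=\alpha'\}$, with norm $\|\cdot\|$. A linear form $v$ is identified with its coefficient vector, and multiplication by $v$ is adjoint to the derivative $\partial_v$. Real or complex forms of degrees $k$ and $l$ satisfy

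$$\|f\|\,\|g\|\le\|fg\|\le\tbinom{k+l}{k}^{1/2}\|f\|\,\|g\|. \tag{2.2}$$

The lower bound is Bombieri's inequality [Beauzamy et al. (1990)]. For a form $F$ of degree $k\in\{3,4\}$, define

$$\|F\|_*=\max\{\langle F,pq\rangle:\ p,q\text{ unit forms of degrees }k-2\text{ and }2\}.$$

This is the top singular value of a matrix of size $O(d^2)$, and $\|F\|_*\le C\|F\|$.

Write the moment generating function of $G_j$ as $e^{|t|^2/2+f_j(t)}$, so that $f_j=\mu_j^\top t+t^\top(\Sigma_j-I)t/2$. Let

$$H=\pi_1e^{f_1}+\pi_2e^{f_2},$$

and let $H_k$ and $\kappa_k$ be the parts of degree $k$ of $H$ and $\log H$. If $\mathcal W$ is the linear map sending $t^\alpha$ to the Hermite polynomial $\mathrm{He}_\alpha(x)$, then

$$\langle H_k,p\rangle=P(\mathcal Wp)\quad\text{for forms }p\text{ of degree }k. \tag{2.3}$$

The map $\mathcal W$ is an isometry into $L^2(\gamma)$. Hence two mixtures whose covariances are all $\prec2I$ satisfy $\operatorname{TV}\le\frac12\|H-H'\|$.

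Write $f_2-f_1=u+A$, where $u$ is a linear form and $A$ is a quadratic form. Put

$$s=\pi(1-\pi),\qquad \beta=1-2\pi,\qquad Q=A+\beta u^2/6 .$$

We have $\log H=f_1+\log(1-\pi+\pi e^{u+A})$, and the first four Bernoulli cumulants are $\pi,\ s,\ s\beta,\ s(1-6s)$. Collecting terms gives

$$f_1=\kappa_1+\kappa_2-\pi(u+A)-su^2/2 \tag{2.4}$$

and

$$(Y_3,Y_4):=\Big(\frac{\kappa_3}{s},\frac{2\kappa_4}{s}\Big)=\Phi(u,Q),\qquad \Phi(x,y)=\Big(xy,\ y^2+\frac{2\beta}3x^2y-\frac{1-s}{18}x^4\Big). \tag{2.5}$$

The next identity is what makes these equations stable for every weight $\pi$.

**Proposition 2.2.** *The Jacobian matrix of $\Phi$ satisfies $\det\Phi'(u,Q)=2D$, where*

$$D=A^2+u^4/12,\qquad \|D\|\ge c\max\{|u|^4,\|Q\|^2\}.$$

## 3. Mixture identification via Rayleigh optimization

MIRO builds a list of polynomially many candidates and selects one. Different branches use the same fresh batch for the same step. A branch is abandoned if it produces an invalid Gaussian or exceeds the time allowed for a subroutine. Below, $K_0$ is a large absolute constant. There are three subroutines.

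**Isolation.** Given a quadratic $h$, $\mathrm{Isolate}(h)$ keeps the points of a fresh batch that lie in $S=\{|h|>L^{5/4}\}$. It applies to them the estimator for a Gaussian truncated to the known set $S$ (Fact 2 below).

**Peeling.** Given the weights and an estimate $\Gamma_0$ of $G_a$, $\mathrm{Peel}(a,\Gamma_0)$ returns two proposals for the other component $G_b$.

For the first proposal, find the $\Gamma_0$-normalized $q$ that maximizes $\widehat P(q)$ on a fresh batch, and return $\mathrm{Isolate}(q/K_0)$.

For the second, let $T=\lceil4L\rceil$. In round $t=0,\dots,T-1$ we hold affine functions $\ell_1,\dots,\ell_t$ and set

$$\Omega_t=\Big\{\sum_{i\le t}\ell_i^2\le1\Big\},\qquad d\Gamma_t=Z_t^{-1}\exp\Big(-\tfrac12\sum_{i\le t}\ell_i^2\Big)d\Gamma_0,$$

where $Z_t$ is the normalizing constant. Take a fresh batch, let $\widehat\Gamma_0$ be the empirical measure of $n$ simulated points from $\Gamma_0$, and define

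$$E_t(q)=\{\widehat P(q1_{\Omega_t})-\pi_a\widehat\Gamma_0(q1_{\Omega_t})\}/\pi_b .$$

In coordinates $y$ in which $\Gamma_t=\gamma$, compute

$$\hat\mu=E_t(y),\qquad \hat\Sigma=I+E_t(yy^\top-I)-\hat\mu\hat\mu^\top .$$

If $\hat\Sigma\succeq L^{-4}I$, return $N(\hat\mu,\hat\Sigma)$. Otherwise put $\ell_{t+1}=2v^\top(y-\hat\mu)$, where $v$ is a unit eigenvector for the smallest eigenvalue of $\hat\Sigma$. If all $T$ rounds are used, return the Gaussian with the sample mean and covariance of those points of a fresh batch that lie in $\Omega_T$.

**Inversion.** Given estimates of $Y_3,Y_4$ and a noise level $\eta$, this subroutine returns a list of pairs $(\hat u,\hat Q)$. It finds starting values by implicit differentiation, refines them by Gauss–Newton steps, and then corrects the cubic equation. Section 7.4 specifies these stages.

The full procedure is as follows.

1. Apply the robust estimator of Fact 1 to the first batch, with contamination level $2L^{C_0}\varepsilon$, and add the result to the list. Then change coordinates so that this batch has mean $0$ and covariance $I$. Run steps 2 and 3 for every multiple $\pi$ of $n^{-2}$ in $[L^{C_0}\varepsilon,1/2]$.

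2. Find the $\gamma$-normalized $\hat q$ that maximizes the Rayleigh quotient $\widehat P(q^2)$ on the first batch. For every integer $|k|\le n$, let $\Gamma=\mathrm{Isolate}((\hat q-k)/K_0)$. Add the mixtures of $\Gamma$ with the outputs of $\mathrm{Peel}(2,\Gamma)$.

3. Define $\widehat H_3,\widehat H_4$ by (2.3), with the first batch in place of $P$. Apply inversion to $\widehat Y_3=\widehat H_3/s$ and $\widehat Y_4=2\widehat H_4/s$, with $\eta=L^{C_1}\varepsilon/\pi$ for a suitable absolute constant $C_1$. For each resulting pair set
$$\hat A=\hat Q-\beta\hat u^2/6,\qquad \hat f_1=-\pi(\hat u+\hat A)-s\hat u^2/2,\qquad \hat f_2=\hat f_1+\hat u+\hat A .$$
These define $\widehat G_j=N(\hat\mu_j,\hat\Sigma_j)$. Add the following candidates:
   - (a) the mixture $\pi_1\widehat G_1+\pi_2\widehat G_2$;
   - (b) the mixtures of $\widehat G_1$ with the outputs of $\mathrm{Peel}(1,\widehat G_1)$;
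   - (c) the mixtures of $\Gamma=\mathrm{Isolate}(L^2v^\top(x-\hat\mu_1)/2)$ with the outputs of $\mathrm{Peel}(2,\Gamma)$, where $v$ is a unit eigenvector for the smallest eigenvalue of $\hat\Sigma_1$. Here $\hat\Sigma_1$ need not be positive definite.

4. Select a candidate by Fact 3 on a fresh batch.

Running time is counted in real arithmetic, with exact eigendecompositions and Gaussian sampling. The convex programs need only inverse-polynomial accuracy.

## 4. Estimation of moments and of a single Gaussian

One concentration bound controls all the moments used in steps 2 and 3. Write $\|q\|_j=G_j(q^2)^{1/2}$.

**Lemma 4.1.** *If $P$ is regular, then with probability $1-o(1)$, simultaneously for all quadratics $q,q'$,*

$$|\widehat P(qq')-P(qq')|\le\tilde O(\varepsilon)\sum_{j=1}^2\sqrt{\pi_j}\,\|q\|_j\|q'\|_j. \tag{4.1}$$

*In particular, $P(q^2)/2\le\widehat P(q^2)\le2P(q^2)$.*

We also use three published results. Each algorithm runs in polynomial time and succeeds with probability at least $0.99$.

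**Fact 1** [Diakonikolas et al. (2017, 2019)]. Suppose that at most a fraction $\delta\le c$ of a sample from an arbitrary Gaussian is replaced by arbitrary points. From $d^2\delta^{-2}\log^C(d/\delta)$ such observations, the Gaussian can be estimated to TV error $C\delta\log^C(1/\delta)$.

**Fact 2** [Daskalakis et al. (2018)]. Let $G=N(\mu,\Sigma)$, and let $S$ be a set with a membership oracle and $G(S)\ge1/144$. From $Cd^2\delta^{-2}\log^C(d/\delta)$ observations of $G$ conditioned on $S$, one obtains estimates with $|\Sigma^{-1/2}(\hat\mu-\mu)|\le\delta$ and $\|\Sigma^{-1/2}\hat\Sigma\Sigma^{-1/2}-I\|_F\le\delta$.

**Fact 3** [Devroye and Lugosi (2001); Daskalakis and Kamath (2014)]. Consider $J\ge2$ candidate densities that can be evaluated and sampled. From $n$ observations one can select a candidate whose TV error is at most $C$ times the smallest error plus $C\sqrt{(\log J)/n}$.

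Finally, we use standard inequalities for Gaussian polynomials. A quadratic with $G(q^2)=1$ satisfies $G(q^4)\le81$ and $G(|q|>x)\le Ce^{-cx}$. The Paley–Zygmund inequality then gives $G(|q|\ge1/2)\ge1/144$. A nonzero, nonnegative polynomial $p$ of degree at most $8$ satisfies $G(p\le\delta\,G(p))\le C\delta^{1/8}$ [Carbery and Wright (2001)].

## 5. Theoretical properties

### 5.1. The rate of convergence

**Theorem 5.1.** *There is an absolute constant $C$ with the following property. For every $d\ge1$, $N\ge2$ and every mixture $P$ of two nondegenerate Gaussians on $\mathbb R^d$, MIRO runs in time polynomial in $N$ and $d$. With probability at least $0.9$ it returns a mixture $\widetilde P$ of at most two Gaussians such that*

$$\operatorname{TV}(\widetilde P,P)\le C\,\frac{d\,(\log N)^C}{\sqrt N}.$$

The lower bound for a single Gaussian shows that only the logarithmic factor can be improved. Running the method $O(\log(1/\delta))$ times and selecting among the outputs gives the following.

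**Corollary 5.1.** *For $\tau,\delta\in(0,1/2)$, a mixture of two Gaussians can be learned to TV error $\tau$, with probability $1-\delta$ and in polynomial time, from $Cd^2\tau^{-2}\log^C(d/\tau)\log(1/\delta)$ observations.*

### 5.2. Guarantees for the subroutines

In the first two propositions $P$ is regular and $\{a,b\}=\{1,2\}$.

**Proposition 5.1.** *If $G_a(h^2)\le1$ and $G_b(h^2)\ge L^3$, then with probability at least $0.98$ the output $\Gamma$ of $\mathrm{Isolate}(h)$ satisfies $\rho(G_b\mid\Gamma)=\tilde O(\varepsilon)/\pi_b$.*

**Proposition 5.2.** *If the weights are correct and $\rho(G_a\mid\Gamma_0)=\tilde O(\varepsilon)/\pi_a$, then with probability at least $0.97$ one output of $\mathrm{Peel}(a,\Gamma_0)$ is within TV distance $\tilde O(\varepsilon)/\pi_b$ of $G_b$.*

**Proposition 5.3.** *Suppose that $\pi$ is known, $n^{-1}\le\eta\le1$, and $\|\widehat Y_k-Y_k\|_*\le\eta$ for $k=3,4$. Suppose also that*

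$$r:=\max\{|u|,\ \|Q\|^{1/2},\ \eta^{1/4}\}\le n/2 .$$

*In polynomial time, inversion returns a list that with probability at least $0.99$ contains a pair satisfying*

$$|\hat u-u|\le\frac{C\eta(1+r)}{r^3},\qquad \|\hat Q-Q\|\le\frac{C\eta(1+r)}{r^2},\qquad \|\hat u\hat Q-uQ\|\le C\eta. \tag{5.1}$$

**Remark.** For small $r$, the first two bounds control the cubic term only to order $\eta/r$. The third bound removes this loss. It does so without determining the parameters more accurately, which is in general impossible.

## 6. Conclusions and extensions

Up to logarithmic factors, a second Gaussian component costs no additional data, even under a polynomial-time constraint. We have not optimized the logarithmic factors or the exponent of the running time, and we make no claim about practical speed.

The closest polynomial-time results for general covariances are those of Kalai, Moitra and Valiant (2010) and Hardt and Price (2015). Both reduce the problem to low-dimensional projections. The rate of Hardt and Price is optimal for their parameter loss, but not for total variation. The methods of Kane (2021), Liu and Moitra (2021) and Bakshi et al. (2022) also tolerate outliers, and they use larger polynomial sample sizes. Sharper rates have been obtained for restricted models, such as $d=1$ [Daskalakis and Kamath (2014)] and a known common covariance [Wu and Zhou (2021); Doss et al. (2023)].

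Several ingredients of MIRO have precedents.

- The criterion and the variance formula come from Fan et al. (2015). The top eigenvector of a fourth-moment matrix also drives the covariance filter of Diakonikolas et al. (2019).
- Cumulant equations for two components go back to Pearson and are used by Hardt and Price. Liu and Moitra work with polynomial generating functions.
- Kalai, Moitra and Valiant use directions of small variance to separate components. Kamath et al. (2019) use repeated rescaling in private covariance estimation.
- Recovering a factor from its expansion at a point is classical in polynomial factorization [Kaltofen (1985)].

The main new step is Proposition 5.3, which solves the cumulant equations with dimension-free constants under noise bounded only in $\|\cdot\|_*$. Together with peeling, it covers all weights and separations.

There is evidence that the theorem does not extend to three components. Three Gaussians on the line can share five moments with $N(0,1)$, and Diakonikolas, Kane and Stewart (2017) hide such mixtures along an unknown direction. The calculations of Dudeja and Hsu (2024) suggest that efficient methods then need about $d^3$ observations. We do not prove such a lower bound here.

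## 7. Proofs

### 7.1. Proofs of Proposition 2.2 and Lemma 4.1

Differentiating (2.5) and using $\beta^2=1-4s$ gives

$$\tfrac12\det\Phi'(x,y)=y^2-\frac\beta3x^2y+\frac{1-s}9x^4=\Big(y-\frac{\beta x^2}6\Big)^2+\frac{x^4}{12}.$$

Now $D=(A+iu^2/\sqrt{12})(A-iu^2/\sqrt{12})$. By (2.2), $\|D\|\ge\|A\|^2+\|u^2\|^2/12$. Since $Q=A+\beta u^2/6$, Proposition 2.2 follows.

For Lemma 4.1, let $V_j(x)$ list an orthonormal basis of the quadratics in $L^2(G_j)$. Under $G_j$ we have $|V_j|^2\le Cd^2L^2$ outside an event of probability $n^{-10}$. Apply the matrix Bernstein inequality [Tropp (2012)] to the matrices $1\{\text{label}=j\}V_jV_j^\top$, truncated at this level. The truncation changes their mean by $O(d^2n^{-5})$. With probability $1-o(1)$, their average is therefore within

$$C(\varepsilon\sqrt{\pi_j}\,L^{3/2}+\varepsilon^2L^3)=\tilde O(\varepsilon)\sqrt{\pi_j}$$

of $\pi_jI$ in operator norm. Summing over $j$ proves (4.1). The last assertion follows from regularity. ∎

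### 7.2. Proof of Proposition 5.1

The tail bound gives $G_a(S)\le n^{-2}$, and the Paley–Zygmund bound gives $G_b(S)\ge1/144$. With probability $1-o(1)$, the batch has no point of $G_a$ in $S$ and at least $n\pi_b/300$ points of $G_b$ in $S$. Given their number, the latter are independent draws from $G_b$ conditioned on $S$. Fact 2 and Proposition 2.1(iv) give

$$\rho(G_b\mid\Gamma)=\tilde O(d/\sqrt{n\pi_b})\le\tilde O(\varepsilon)/\pi_b. \qquad ∎$$

### 7.3. Proof of Proposition 5.2

Use coordinates in which $\Gamma_0=\gamma$, and put $\rho=\rho(G_b\mid\Gamma_0)$.

Suppose first that $\rho\ge L^2$. By (4.1) with $q'=1$ and Proposition 2.1(ii), every normalized $q$ satisfies

$$|\widehat P(q)-\pi_bG_b(q)|\le\tilde O(\varepsilon)(1+\rho)\le\pi_b\rho/4 .$$

The maximizer therefore has $G_b(q)\ge\rho/2$, while $G_a(q^2)\le C$. Proposition 5.1 applies to $q/K_0$, so the first proposal is accurate.

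Now suppose that $\rho<L^2$. We show by induction that

$$G_b(\ell_i^2)\le L^{-3}\quad(i\le t),\qquad Z_t\le5^{-t/2}. \tag{7.1}$$

*Step 1. Consequences of (7.1).* Gaussian tails and the definition of $\Omega_t$ give

$$G_b(\Omega_t^c)\le n^{-10},\qquad 1_{\Omega_t}\,d\Gamma_0\le2Z_t\,d\Gamma_t\le2\,d\Gamma_t. \tag{7.2}$$

Let the rows of $B$ be the gradients of the $\ell_i$, so that $\Gamma_t$ has precision matrix $I+B^\top B$. In the coordinates $y$, the covariance of $G_b$ has the same eigenvalues as

$$\Sigma_b+\Sigma_b^{1/2}B^\top B\,\Sigma_b^{1/2}.$$

The second term is positive semidefinite with trace at most $TL^{-3}\le1$. The mean of $\Gamma_t$ minimizes $|x|^2+\sum_i\ell_i(x)^2$. Hence the mean of $G_b$ in the coordinates $y$ has squared norm at most $|\mu_b|^2+\sum_i\ell_i(\mu_b)^2\le|\mu_b|^2+1$. By (2.1), $\rho(G_b\mid\Gamma_t)=\tilde O(1)$.

*Step 2. Accuracy of $E_t$.* For $\Gamma_t$-normalized $q$, the quantity $\pi_b\{E_t(q)-G_b(q)\}$ is the sum of sampling errors and

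$$\pi_a(G_a-\Gamma_0)(q1_{\Omega_t})-\pi_bG_b(q1_{\Omega_t^c}).$$

By Cauchy–Schwarz, Proposition 2.1(iii) and (7.2), the first term is at most $C\pi_a\rho(G_a\mid\Gamma_0)=\tilde O(\varepsilon)$ in absolute value. The second is $\tilde O(n^{-5})$.

For the sampling errors, let $V$ list an orthonormal basis of the quadratics in $L^2(\Gamma_t)$. We have $G_b(|V|^2)=\tilde O(d^2)$ and $\Gamma_0(|V|^21_{\Omega_t})\le Cd^2$. Also,

$$G_a(|V|^21_{\Omega_t})\le C\,\Gamma_0(|V|^41_{\Omega_t})^{1/2}\le Cd^2 .$$

By Chebyshev's inequality, both empirical means of $V1_{\Omega_t}$ have Euclidean error $\tilde O(\varepsilon)$, except with probability $1/(100T)$. Thus $\hat\mu$ and $\hat\Sigma$ estimate the parameters of $G_b$ in the coordinates $y$ with Euclidean and Frobenius error $\tilde O(\varepsilon)/\pi_b$.

*Step 3. The update.* If $\hat\Sigma\succeq L^{-4}I$, Proposition 2.1(iii)–(iv) finishes the proof. Otherwise

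$$G_b(\ell_{t+1}^2)\le4\{L^{-4}+\tilde O(\varepsilon)/\pi_b\}\le L^{-3}.$$

Since $\ell_{t+1}$ has variance $4$ under $\Gamma_t$, we have $Z_{t+1}=Z_t\,\Gamma_t(e^{-\ell_{t+1}^2/2})\le Z_t/\sqrt5$. This proves (7.1) for $t+1$.

If all rounds are used, then $G_a(\Omega_T)\le C\,\Gamma_0(\Omega_T)^{1/2}\le Cn^{-3/2}$. With probability $1-o(1)$, the points of the last batch in $\Omega_T$ are exactly those drawn from $G_b$. Their sample mean and covariance give TV error $O(d/\sqrt{n\pi_b})$ with probability at least $0.99$. ∎

### 7.4. Proof of Proposition 5.3

We first locate the linear factor of a noisy cubic. By the *top $k$ directions* of a cubic form $R$ we mean the span of the top $k$ right singular vectors of the map $w\mapsto\partial_wR$. The operator norm of this map is $\|R\|_*$.

**Lemma 7.1.** *There are absolute constants $c_1>0$ and $k_1$ with the following property. Let $R=\ell q+E$, where $\ell$ and $q$ are nonzero linear and quadratic forms and $\|E\|_*\le c_1|\ell|\|q\|$. Then $\ell$ is within distance $|\ell|/4$ of the top $k_1$ directions of $R$.*

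*Proof.* Assume $|\ell|=\|q\|=1$ and put $F=\ell q$. The squared singular values of $w\mapsto\partial_wF$ sum to $3\|F\|^2\le9$. By Weyl's inequality, every unit $w$ orthogonal to the top $k_1$ directions of $R$ satisfies

$$\|\partial_wF\|\le3k_1^{-1/2}+2c_1 .$$

Let $a>0$ be the distance from $\ell$ to these directions, and choose such a $w$ with $\ell(w)=a$. The form $F$ vanishes at $t-\ell(t)w/a$, so Taylor's formula gives

$$F=-\sum_{j=1}^3\frac{(-\ell/a)^j}{j!}\,\partial_w^jF .$$

By (2.2), $1\le\|F\|\le Ca^{-3}\|\partial_wF\|$. Hence $a\le1/4$ when $k_1$ is large and $c_1$ is small. ∎

Inversion tries every power of two $\lambda\in[\eta^{1/4},n]$. Consider one with $r\le\lambda\le2r$, and replace $t$ by $t/\lambda$. After this rescaling $|u|,\|Q\|\le1$, and the errors in $\widehat Y_3,\widehat Y_4$ are at most $\eta_3=\eta/\lambda^3$ and $\eta_4=\eta/\lambda^4$. Put $\theta=\eta_3+\eta_4$. It suffices to find a pair with

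$$|\hat u-u|+\|\hat Q-Q\|\le C\theta,\qquad \|\hat u\hat Q-uQ\|\le C\eta_3. \tag{7.3}$$

Let $\theta_0<1/16$ be a small absolute constant. If $\theta\ge\theta_0$, the pair $(0,0)$ satisfies the first bound in (7.3), and we go to Step 3. Otherwise $\lambda>2\eta^{1/4}$, so the rescaled pair has $\max\{|u|,\|Q\|^{1/2}\}\ge1/2$. Proposition 2.2 then gives $\|D\|\ge c$.

*Step 1. Starting values.* Let $\mathcal K_k$ be the convex hull of the products $pq$ that appear in the definition of $\|\cdot\|_*$. It is the linear image of a nuclear norm ball. By (2.5), $Y_k\in C\mathcal K_k$. A semidefinite program finds $\widetilde Y_k\in C\mathcal K_k$ with $\|\widetilde Y_k-\widehat Y_k\|_*\le2\theta$. Since $\widetilde Y_k-Y_k\in2C\mathcal K_k$,

$$\|\widetilde Y_k-Y_k\|^2\le2C\|\widetilde Y_k-Y_k\|_*\le C'\theta .$$

Draw a standard complex Gaussian vector $z\in\mathbb C^d$. A form $F$ of degree $k$ satisfies

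$$\mathbb E|F(z)|^2=\|F\|^2,\qquad \mathbb E|\nabla F(z)|^2=k\|F\|^2,\qquad \mathbb E\|\nabla^2F(z)\|_F^2=k(k-1)\|F\|^2 .$$

Apply Markov's inequality, and apply the Carbery–Wright inequality to $|D(z)|^2$. With probability at least $0.99$, all of the following hold:

- $|u(z)|+|Q(z)|+|\nabla Q(z)|\le C$;
- $|D(z)|\ge c$;
- the gradients and Hessians of $\widetilde Y_k-Y_k$ at $z$ have Euclidean and Frobenius norm at most $C\sqrt\theta$.

Put $\omega=(u(z),Q(z))\in\mathbb C^2$, $Y=(Y_3,Y_4)$ and $\xi_i=(\partial_iu,\partial_iQ(z))$. The chain rule gives

$$\partial_iY(z)=\Phi'(\omega)\xi_i,\qquad \partial_i\partial_jY(z)=\Phi'(\omega)(0,\partial_i\partial_jQ)+\Phi''(\omega)[\xi_i,\xi_j].$$

The $2\times2$ matrix $\Phi'(\omega)$ has bounded entries and determinant $2D(z)$, so its inverse is bounded. Solve the first system for the $\xi_i$, and then the second for $\nabla^2Q$. This determines $u$ and $Q$. Near the true values, the solution is Lipschitz in $\omega$, $\nabla Y(z)$ and $\nabla^2Y(z)$ with an absolute constant.

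Use $\widetilde Y$ in place of $Y$, try every $\omega$ in a grid of mesh $\sqrt\theta$ in a bounded ball, and take real parts. One of the $O(\theta^{-2})$ resulting pairs is within $C\sqrt\theta$ of $(u,Q)$.

*Step 2. Gauss–Newton refinement.* Suppose a pair $\psi'=(u',Q')$ is within $e\le c$ of $\psi=(u,Q)$. Let $\mathcal J$ be multiplication by the polynomial matrix $\Phi'(u',Q')$, acting on pairs $\Delta$ consisting of a linear and a quadratic form. Let $D'$ be the form $D$ associated with $\psi'$. Cramer's rule gives

$$2D'\Delta=\operatorname{adj}\{\Phi'(u',Q')\}\,\mathcal J\Delta .$$

Proposition 2.2 and (2.2) therefore imply $\|\mathcal J\Delta\|\ge c\|\Delta\|$.

Replace $\psi'$ by $\psi'+\hat\Delta$, where $\hat\Delta$ minimizes $\|\widehat Y-\Phi(\psi')-\mathcal J\Delta\|$. We have

$$\widehat Y-\Phi(\psi')=\mathcal J(\psi-\psi')+R+(\widehat Y-Y),\qquad \|R\|\le Ce^2 .$$

Each entry of $\mathcal J\Delta$ is a sum of boundedly many products of the kind that defines $\|\cdot\|_*$. For example, $u'Q'\Delta_1=(u'\Delta_1)Q'$. Hence $|\langle\widehat Y-Y,\mathcal J\Delta\rangle|\le C\theta\|\Delta\|$. For the new error $\Delta=\psi'+\hat\Delta-\psi$, the normal equations give

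$$c^2\|\Delta\|^2\le\|\mathcal J\Delta\|^2\le C(e^2+\theta)\|\Delta\| .$$

If $\theta_0$ is small enough, $O(\log(1/\theta))$ iterations reduce the error to $C\theta$.

*Step 3. Correction of the cubic equation.* We now have a pair $(u_0,Q_0)$ with $|u_0-u|,\|Q_0-Q\|\le K\theta$, where $K$ is an absolute constant. Build a tree of linear forms with root $u_0$, and put $b_i=2^{-i}K\theta$. At a node $v$ of depth $i$, solve the convex feasibility problem

$$\|Q'-Q_0\|\le K_1\theta,\qquad \|vQ'-\widehat Y_3\|_*\le K_1\eta_3, \tag{7.4}$$

where $K_1$ is a large absolute constant. If it is feasible, add $(v,Q')$ to the list.

Write $F_\perp$ for the composition of a form $F$ with the projection onto $v^\perp$. This operation respects products, is an orthogonal projection for $\|\cdot\|$, and does not increase $\|\cdot\|_*$. Let $U$ be the span of $v$ and the top $k_1$ directions of each of the two cubics

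$$\widehat Y_3-vQ_0\qquad\text{and}\qquad(\widehat Y_3)_\perp .$$

The children of $v$ are the points $v+w$, where $w$ runs over a $b_i/4$-net of the ball of radius $b_i$ in $U$. Their number is bounded by an absolute constant.

Suppose that $\delta=u-v$ has $|\delta|\le b_i$. We claim that either (7.4) is feasible or $\operatorname{dist}(\delta,U)\le|\delta|/4$. In the latter case some child is within $b_{i+1}$ of $u$. Choose $K_2$ large in terms of $K$ and $c_1$, and then $K_1$ large in terms of $K_2$. There are four cases.

1. *$|\delta|\|Q\|\ge K_2(\theta|v|+\eta_3)$.* We have
$$\widehat Y_3-vQ_0=\delta Q+v(Q-Q_0)+(\widehat Y_3-Y_3).$$
The last two terms have $\|\cdot\|_*$-norm at most $c_1|\delta|\|Q\|$, so Lemma 7.1 gives the claim.

2. *$|\delta_\perp|\|Q_\perp\|\ge K_2\eta_3$.* Here $(\widehat Y_3)_\perp=\delta_\perp Q_\perp+(\widehat Y_3-Y_3)_\perp$. Lemma 7.1 locates $\delta_\perp$, and $\delta-\delta_\perp$ is a multiple of $v$.

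3. *$|\delta|\|Q\|\le2K_2\eta_3$.* Then $Q'=Q$ satisfies (7.4).

4. *None of the above.* Then $0<|\delta|\|Q\|\le2K_2\theta|v|$. The cubic $\delta Q-\delta_\perp Q_\perp$ vanishes on $v^\perp$, so it equals $vZ$ for a quadratic form $Z$. By (2.2),
$$|v|\|Z\|\le\|vZ\|\le\|\delta Q\|\le\sqrt3\,|\delta|\|Q\|,$$
and so $\|Z\|\le4K_2\theta$. Since $v(Q+Z)-uQ=-\delta_\perp Q_\perp$ has norm at most $\sqrt3K_2\eta_3$, the form $Q'=Q+Z$ satisfies (7.4).

Case 3 applies as soon as $b_i\le\eta_3$, and we stop the tree at that depth. The depth is $O(\log n)$, so the tree has polynomial size. By the claim, (7.4) is feasible at some node with $|v-u|\le K\theta$.

The pair returned there satisfies the first bound in (7.3). The cubic $F=vQ'-uQ$ has $\|F\|_*\le(K_1+1)\eta_3$. Choose orthonormal coordinates in which $u$ and $v$ involve only $t_1,t_2$. Every monomial of $F$ contains $t_1$ or $t_2$, so

$$\|F\|^2\le\|\partial_1F\|^2+\|\partial_2F\|^2\le2\|F\|_*^2 .$$

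This is the second bound in (7.3). Undoing the rescaling gives (5.1). ∎

### 7.5. Proof of Theorem 5.1

Round $\pi$ down to a multiple of $n^{-2}$. This changes $P$ by at most $n^{-2}$ in TV, and it changes the law of the whole sample by $o(1)$. We may therefore assume that $\pi$ lies on the grid.

The list has polynomial size, so by Fact 3 it suffices to find one candidate with error $\tilde O(\varepsilon)$. We follow one successful branch. Its input at each stage is determined by earlier batches and earlier randomness, so no union bound over branches is needed.

If $P$ is not regular, then with probability $1-o(1)$ at most a fraction $2L^{C_0}\varepsilon$ of the first batch comes from $G_2$. Fact 1 then gives a candidate with error at most $L^{C_0+C}\varepsilon$, which suffices. From now on $P$ is regular and (4.1) holds for the first batch. We use the coordinates of step 1 of the procedure.

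*Step 1. The standardized mixture.* Put $\rho_j=\rho(G_j\mid\gamma)$ and

$$g=\max\{G_2(q)-G_1(q): q\text{ is }\gamma\text{-normalized}\}.$$

Normalized quadratics have $\widehat P(q)=0$. Hence (4.1) and Proposition 2.1(ii) give $|P(q)|\le\tilde O(\varepsilon)(1+\rho_1+\rho_2)$. Also,

$$G_1(q)=P(q)-\pi\{G_2(q)-G_1(q)\},\qquad G_2(q)=P(q)+\pi_1\{G_2(q)-G_1(q)\}.$$

It follows that

$$\rho_1+\rho_2\le2g+1,\qquad |P(q)|\le\tilde O(\varepsilon)(1+g),\qquad \rho_1\le2\pi(1+g). \tag{7.5}$$

For a linear form $q$ we have $G_1(q^2)\le2P(q^2)\le4\widehat P(q^2)$. Thus $\Sigma_1+\mu_1\mu_1^\top\preceq4I$ and $\rho_1\le C\sqrt d$. By Proposition 2.1(i), every normalized $q$ satisfies

$$\operatorname{var}_{G_1}(q)\le C,\qquad |\operatorname{var}_{G_1}(q)-1|\le C\pi(1+g). \tag{7.6}$$

*Step 2. Distant components: $g\ge L^2$.* Let $\Lambda(q)=G_2[\{q-G_1(q)\}^2]$. The last two terms of (1.1) sum to a number between $\pi\Lambda(q)/2$ and $\pi\Lambda(q)$. By (4.1), (7.5) and (7.6), all remaining contributions to $\widehat P(q^2)-1$ total at most

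$$C\pi(1+g)+\tilde O(\varepsilon)(1+g)^2\le\pi g^2/10 .$$

Thus, for every normalized $q$,

$$\tfrac12\pi\Lambda(q)-\tfrac1{10}\pi g^2\le\widehat P(q^2)-1\le\pi\Lambda(q)+\tfrac1{10}\pi g^2 .$$

Some $q$ has $\Lambda(q)\ge g^2$, so the maximizer $\hat q$ has $\Lambda(\hat q)\ge g^2/4$.

Let $k$ be the integer nearest to $G_1(\hat q)$, and note that $|k|\le n$. The quadratic $h=(\hat q-k)/K_0$ satisfies $G_1(h^2)\le1$ and $G_2(h^2)\ge L^3$. Propositions 5.1 and 5.2 give estimates of $G_2$ and $G_1$ with TV errors $\tilde O(\varepsilon)/\pi_2$ and $\tilde O(\varepsilon)/\pi_1$. Their mixture has error $\tilde O(\varepsilon)$.

*Step 3. Cumulants when $g<L^2$.* By (7.5), $\|f_1\|$ and $\|f_2\|$ are $\tilde O(1)$, and $\|H_1\|$ and $\|H_2\|$ are $\tilde O(\varepsilon)$.

Let $p,q$ be unit forms of degrees $k-2$ and $2$, where $k\in\{3,4\}$. The polynomial $\mathcal W(pq)$ equals $(\mathcal Wp)(\mathcal Wq)$ minus its projection onto the quadratics in $L^2(\gamma)$. That projection has norm at most $9$. Applying (4.1) to both terms gives $\|\widehat H_k-H_k\|_*=\tilde O(\varepsilon)$.

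Every term of $\kappa_k-H_k$ for $k\le4$ contains $H_1$ or $H_2$, and $\|H_3\|=\tilde O(1)$. Hence

$$\|\kappa_1\|+\|\kappa_2\|=\tilde O(\varepsilon),\qquad \|\widehat Y_k-Y_k\|_*\le\eta=L^{C_1}\varepsilon/\pi\quad(k=3,4)$$

for a suitable $C_1$. Proposition 5.3 supplies a pair satisfying (5.1), with $r=\tilde O(1)$. Let $r_0$ be a small absolute constant.

*Step 4. Close components: $r\le r_0$.* Replace each $f_j$ by $f_j^\circ=f_j-\kappa_1-\kappa_2$. All covariances are close to $I$, so this changes the mixture by $\tilde O(\varepsilon)$ in TV. Let $H^\circ$ be the generating function of the new mixture, and let $H^{\rm a}$ be that of candidate (a).

Both series have constant term $1$ and no terms of degree one or two. Their cubic terms are $suQ$ and $s\hat u\hat Q$, which differ by at most $C\pi\eta$ by (5.1).

For higher degrees, let $a$ be a linear form and $B$ a quadratic form. The part of degree $m$ of $e^{a+B}$ is

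$$e_m(a,B)=\sum_{j\le m/2}\frac{a^{m-2j}B^j}{(m-2j)!\,j!}.$$

By (2.2), a product of forms of total degree $m$ has norm at most $\sqrt{m!}$ times the product of their norms. Moreover, $\sqrt{m!}\le3^{m/2}(m-2j)!\,j!$. If $|a|,|a'|\le Cr$ and $\|B\|,\|B'\|\le Cr^2$, telescoping therefore gives

$$\|e_m(a,B)-e_m(a',B')\|\le C^mr^{m-1}\{|a-a'|+\|B-B'\|/r\}.$$

Apply this to $f_j^\circ$ and $\hat f_j$. The size conditions follow from (5.1) and $\eta\le r^4$. By (2.4) and (5.1), the expression in braces is at most $C\pi\eta/r^3$ for $j=1$ and at most $C\eta/r^3$ for $j=2$. The second component has weight $\pi$, so

$$\|H^\circ-H^{\rm a}\|\le C\pi\eta+\pi\eta\sum_{m\ge4}C^mr^{m-4}\le C\pi\eta=\tilde O(\varepsilon),$$

provided that $r_0$ is small enough. Candidate (a) thus has error $\tilde O(\varepsilon)$.

*Step 5. The remaining case: $r>r_0$.* By (2.4) and (5.1),

$$|\hat\mu_1-\mu_1|+\|\hat\Sigma_1-\Sigma_1\|_F=\tilde O(\varepsilon+\pi\eta)=\tilde O(\varepsilon).$$

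If $\Sigma_1\succeq L^{-4}I$, Proposition 2.1(iv) gives $\rho(G_1\mid\widehat G_1)=\tilde O(\varepsilon)$. By Proposition 5.2, a candidate of type (b) has error $\tilde O(\varepsilon)$.

Otherwise, the vector $v$ in (c) satisfies $v^\top\Sigma_1v\le3L^{-4}$. The function $h=L^2v^\top(x-\hat\mu_1)/2$ then has $G_1(h^2)\le1$. The first batch has covariance $I$, so $P(h^2)\ge\widehat P(h^2)/2\ge L^4/8$, and hence $G_2(h^2)\ge L^3$. By Propositions 5.1 and 5.2, a candidate of type (c) has error $\tilde O(\varepsilon)$.

The successful branch uses inversion, the initial isolation, peeling and the final selection at most once each. Its total failure probability is at most $0.07+o(1)$. Since $\varepsilon\le Cd\sqrt{(\log N)/N}$, the theorem follows. ∎
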